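# Function fields and their embeddings from rational ℓ-adic cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** A function field of dimension at least two over an algebraically closed field is determined, up to perfect closure, by its generic cohomology ring with $\mathbb Q_\ell$-coefficients. No lattice, Galois action or Hodge structure is needed. This answers a question of Topaz, and the result holds for embeddings as well as isomorphisms. We also remove the lattice from the pro-$\ell$ Bogomolov–Pop reconstruction theorem, and prove a Hom-form of it over uncountable constant fields.

## 1. Introduction

Fix a prime $\ell$. A *function field* $K|k$ is a finitely generated extension of an algebraically closed field, of characteristic $\ne\ell$ unless stated otherwise. Its perfect closure is $K^i$. We use two cohomology theories.

* **Galois cohomology** $H^n(K,\mathbb Q_\ell(n))$. In degree one this is the Banach space $H_K=\widehat K\otimes\mathbb Q$, whose unit ball is $\widehat K=\varprojlim K^\times/\ell^n$.
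* **Generic cohomology** $H^n(K|k,\Lambda)=\varinjlim_U H^n(U,\mathbb Q_\ell(n))\otimes\Lambda$. Here $U$ runs over the nonempty open subsets of a model, and $\Lambda\supseteq\mathbb Q_\ell$ is any field.

In both theories $[x]$ denotes the Kummer class of $x\in K^\times$.

### Known results

Let $d=\operatorname{trdeg}(K|k)\ge2$. For $k=\overline{\mathbb F}_p$, Bogomolov–Tschinkel [BT2, BT4] and Pop [P1] recovered $K^i$ from its pro-$\ell$ abelian-by-central Galois group. This datum amounts to $\widehat K$ together with the relation $\alpha\cup\beta=0$. Using Pop's theorem [P2], Topaz [T1] recovered $K^i$ from integral Galois or generic cohomology when $d\ge3$, given the Galois action of a non-local field of definition.

The best results known to me are two 2026 preprints of OpenAI. The first [O1] proves the isomorphism form of the Bogomolov–Pop conjecture, with $\mathbb Z_\ell$-coefficients, for all $k$ and all $d\ge2$. The second [O2] proves its analogue with $\mathbb F_\ell$-coefficients. Both concern isomorphisms only, and both need the lattice $\widehat K$ or its reduction.

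With rational coefficients, Topaz [T2] recovered $K|k$, for $k\subseteq\mathbb C$, from generic Betti cohomology with its mixed Hodge structure. In [T1, §7] he asks whether either $\mathbb Q_\ell$-cohomology ring determines $K$, given the Galois action of a finitely generated field.

### New results

Let $L|k'$ be a second function field, of characteristic exponent $p$. Let $\phi$ be a linear map from the degree-one cohomology of $K$ to that of $L$, in either theory.

* $\phi$ is **admissible** if it is injective, if $\alpha\cup\beta=0$ implies $\phi\alpha\cup\phi\beta=0$, and if $\phi[x]\cup\phi[y]\ne0$ for some $x,y\in K^\times$.
* $\phi$ is a **cup-isomorphism** if it is bijective and $\alpha\cup\beta=0\iff\phi\alpha\cup\phi\beta=0$. For $d\ge2$ such a map is admissible.
* $\phi$ is **geometric** if there are a nonzero scalar $\epsilon$ and a field embedding $\sigma:K^i\to L^i$, with $\sigma^{-1}(k')=k$, such that $\phi[x]=\epsilon[\sigma x]$ for all $x\in K^\times$.

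**Theorem A.** *Every admissible map $H^1(K|k,\Lambda)\to H^1(L|k',\Lambda)$ is geometric. If it is a cup-isomorphism, then $\sigma$ is an isomorphism.*

**Theorem B.** *If $d\ge2$, every continuous cup-isomorphism $H_K\to H_L$ equals $\epsilon\sigma_*$, where $\epsilon\in\mathbb Q_\ell^\times$ and $\sigma:K^i\to L^i$ is an isomorphism with $\sigma(k)=k'$.*

**Theorem C.** *If $k$ is uncountable, every admissible map $H_K\to H_L$ that is a homeomorphism onto its image is geometric, and equals $\epsilon\sigma_*$.*

In each theorem, $(\epsilon,\sigma)$ is unique up to replacement by $(p^{-n}\epsilon,\mathrm{Frob}^n\sigma)$ with $n\in\mathbb Z$.

**Corollary D.** *Let $k$ be uncountable. Let $\Theta:\mathrm{Gal}_L\to\mathrm{Gal}_K$ be a continuous open homomorphism of absolute Galois groups that is nonzero on $H^2(-,\mathbb Q_\ell)$. Then there is a field embedding $\sigma:\overline K\to\overline L$, with $\sigma^{-1}(k')=k$, such that $\tau\sigma=\sigma\Theta(\tau)$ for all $\tau\in\mathrm{Gal}_L$.*

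Theorem A answers Topaz's question for generic cohomology. Theorem B answers it for Galois cohomology with its natural topology. Neither uses a Galois action, and the case $\phi(\widehat K)=\widehat L$ of Theorem B is the theorem of [O1].

By Artin's comparison theorem and extension of scalars, Theorem A also applies to Betti cohomology with coefficients in any field of characteristic zero. So the Hodge structure in [T2] is not needed to determine $K|k$.

Two restrictions in the statements are necessary.

1. Theorem A can describe $\phi$ only on Kummer classes. For $k=\mathbb C\subseteq\Lambda$, multiplication by $c^{a-b}$ on the pieces $I^{a,b}$ of Deligne's splitting is a ring automorphism. It fixes Kummer classes and scales holomorphic $1$-forms by $c$.
2. Corollary D needs a nondegeneracy hypothesis. The group $\mathrm{Gal}_{\mathbb C(t,u)}$ surjects onto the free profinite group $\mathrm{Gal}_{\mathbb C(t)}$, and hence onto $\mathrm{Gal}_{\mathbb C(A)}$ for an abelian surface $A$.

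I do not prove Theorem C for countable $k$, and I do not treat finite coefficients.

### Method

Section 3 shows that large isotropic subspaces come from curves, in the tradition of Castelnuovo–de Franchis and Arapura [A]. Section 4 shows that a linear relation among classes from three different curves comes from a one-dimensional algebraic group. This recovers $K^\times\otimes\mathbb Q$ up to one scalar.

Section 5 recovers addition. Its result is a variant of theorems of Bogomolov–Tschinkel [BT3] and Cadoret–Pirutka [CP], proved here for embeddings in all characteristics. Section 6 is needed only for Theorem B, and adapts the Hurwitz estimate of [BT4, §6] and [O1]. No earlier reconstruction theorem is used.

## 2. Preliminaries

In §§2–4 we write $H_M$ also for $H_M\otimes_{\mathbb Q_\ell}\Lambda$. Whenever topology is used, $\Lambda=\mathbb Q_\ell$.

Let $M|m$ be a function field. The group $M^\times/m^\times$ is free abelian, since it embeds in the divisor group of a normal projective model. Hence $\widehat M$ is torsion-free and $(M^\times/m^\times)\otimes\Lambda$ embeds in $H_M$.

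For function fields $M\subseteq M'$ over $m$, the map $H_M\to H_{M'}$ is injective. For a finite extension this follows from the norm. If $M$ is relatively algebraically closed in $M'$, it holds already modulo each $\ell^n$.

**Residues.** Let $Y$ be a smooth model of $M$. A prime divisor $D\subset Y$ gives a residue map $\partial_D:H_M\to\Lambda$. If $\partial_D\alpha=0$, reduction of units defines $\alpha|_D\in H_{m(D)}$. We say that $\alpha$ *vanishes on $D$* if $\partial_D\alpha=0$ and $\alpha|_D=0$. The tame symbol gives
$$\alpha\cup\beta=0,\quad \partial_D\alpha=0,\quad\partial_D\beta\ne0\quad\Longrightarrow\quad\alpha\text{ vanishes on }D.\tag{1}$$
In particular $[x]\cup[y]\ne0$ when $x,y$ are algebraically independent.

The *support* of $\alpha$ is the countable set of $D$ with $\partial_D\alpha\neq0$. By purity, the classes with empty support form the finite-dimensional space $H^1(Y)$. Thus $H^1(M|m,\Lambda)\subseteq H_M$ consists of the classes with finite support. We call these classes *finite*.

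**Curve subfields.** A *curve subfield* is a relatively algebraically closed subfield $F=m(C)\subseteq M$, where $C$ is a smooth projective curve. The extension $M|F$ is regular. Cup products of degree-one classes of $F$ vanish in both theories.

A prime divisor $D$ is *vertical* for $F$ if $\operatorname{ord}_D$ is nontrivial on $F$. By generic flatness, a rational map that contracts infinitely many prime divisors of $Y$ to points has image of dimension at most one. So only finitely many $D\subset Y$ are vertical for both of two distinct curve subfields $F,F'$. Moreover
$$H_F\cap H_{F'}=0.\tag{2}$$
Indeed $FF'=m(C\times C')$, and restriction to $C\times\{c'\}$ is the identity on $H_F$, while it kills every class of $H_{F'}$ on which it is defined.

**Semiabelian varieties.** Let $G$ be a semiabelian variety over $m$, so that $H^1(G)=\operatorname{Hom}(T_\ell G,\Lambda(1))$. View $g\in G(M)$ as a rational map. For $\xi\in H^1(G)$, the class $g^*\xi$ is additive in $g$ and is zero for constant $g$.

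Say that $g$ *generates* $G$ if differences of points of its image generate $G$. Every $g$, after translation by a constant, generates a semiabelian subvariety. Call $\xi$ *faithful* if it is nonzero on every nonzero semiabelian subvariety.

**Lemma 1.**

(a) *If $g$ generates $G$, then $g^*$ is injective. Consequently $g^*\xi\neq0$ whenever $\xi$ is faithful and $g$ is nonconstant.*

(b) *Every finite-dimensional space of finite classes lies in $g^*H^1(G)$ for some $G$ and some generating $g\in G(M)$. A single finite class equals $g^*\xi$ with $g$ generating and $\xi$ faithful.*

*Proof.* (a) For large $n$, the map $Y^{2n}\dashrightarrow G$ given by $\sum(g(y_i)-g(y_i'))$ is dominant, and hence injective on $H^1(G)$. By additivity it kills $\ker g^*$.

(b) Let $\alpha$ be finite. By [dJ], some finite extension $M'$ of $M$ has a smooth projective model, and $\alpha$ extends to an open subset $U$ of that model. For such $U$, the map to Serre's semiabelian Albanese variety $G$ is an isomorphism on $\ell$-adic $H^1$ [SS, Proposition 4.1 and Corollary 4.2]. Thus $\alpha=g'^*\xi$ with $g'\in G(M')$.

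Enlarge $M'$ to be normal over $M$. The sum of the conjugates of $g'$ is defined over a purely inseparable extension of $M$. Multiplying it by a power of the characteristic exponent gives $g\in G(M)$, and $g^*\xi$ is a positive integer multiple of $\alpha$.

For several classes, take products. Then replace $G$ by the subvariety that $g$ generates. For a single class, also divide by the largest semiabelian subvariety on which $\xi$ vanishes. ∎

## 3. Isotropic subspaces come from curves

**Proposition 2.** *Let $W\subseteq H_L$ be a subspace on which the cup product vanishes. Assume one of the following.*

(a) *$W$ is infinite-dimensional and consists of finite classes.*

(b) *$\Lambda=\mathbb Q_\ell$ and $W$ has no countable dense subset.*

*Then $W\subseteq H_F$ for a curve subfield $F$.*

*Proof.* Fix a smooth quasi-projective model $Y$, and let $\mathcal S$ be the union of the supports of the elements of $W$. By (1), each $\alpha\in W$ vanishes on every $D\in\mathcal S$ outside its own support.

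**Case (a).** The set $\mathcal S$ is infinite, since $\dim W=\infty$. Write a nonzero $\alpha\in W$ as $g^*\xi$ with $\xi$ faithful. For all but finitely many $D\in\mathcal S$, the map $g|_D$ is defined and $(g|_D)^*\xi=0$. By Lemma 1(a), $g$ contracts these $D$ to points, so its image is a curve.

Hence $\alpha\in H_F$ for a curve subfield $F$ for which all but finitely many $D\in\mathcal S$ are vertical. This last property determines $F$ independently of $\alpha$.

**Case (b).** The groups $H^1(U,\mu_{\ell^n})$ are finite for open $U\subseteq Y$. So the classes supported in a given countable set form a space with a countable dense subset. Therefore $\mathcal S$ is uncountable.

*Claim. Uncountably many $D\in\mathcal S$ are vertical for one curve subfield $F$.*

Fix $0\ne\alpha\in W$. If $\alpha$ is finite, the argument of (a) proves the claim. Otherwise let $A_1,A_2,\dots$ be its support. Let $\mathcal Z$ be the countable set of irreducible components of the intersections $A_i\cap A_j$, $i\neq j$.

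If $\alpha$ vanishes on $D$, then every component $Z$ of $D\cap A_i$ belongs to $\mathcal Z$. Indeed, suppose not. Then $A_i$ is the only member of the support containing $Z$. Let $t$ be its equation in the factorial ring $\mathcal O_{Y,Z}$. The class $\alpha-(\partial_{A_i}\alpha)[t]$ lies in the closed span of the classes of units of this ring. So at a prime divisor $Z'$ over $Z$ on the normalization of $D$, the class $\alpha|_D$ has residue $(\partial_{A_i}\alpha)\operatorname{ord}_{Z'}(t)\ne0$. This is a contradiction.

Fix a projective embedding of $Y$. By Bézout's inequality, two distinct prime divisors of degree at most $e$ share at most $e^2$ members of $\mathcal Z$. Since $\mathcal Z$ has countably many finite subsets, only countably many prime divisors contain infinitely many members of $\mathcal Z$. Thus, for uncountably many $D\in\mathcal S$, the set $D\setminus\bigcup_iA_i$ contains a nonempty smooth open subset $D^\circ$ of $D$.

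Put $U_r=Y\setminus(A_1\cup\dots\cup A_r)$. The Gysin sequence gives $\dim H^1(U_r)\ge r-\dim H^2(Y)$. So for each such $D$, the map $H^1(U_r)\to H^1(D^\circ)$ has nonzero kernel for some $r$. One value of $r$ works for uncountably many $D$.

Choose a generating $g\in G(L)$ with $H^1(U_r)\subseteq g^*H^1(G)$. For all but finitely many of these $D$, the map $g|_D$ is defined, and by Lemma 1(a) it does not generate $G$. A semiabelian variety has only countably many semiabelian subvarieties. So for one proper subvariety $G'$, the nonconstant map $Y\dashrightarrow G/G'$ contracts uncountably many $D\in\mathcal S$ to points. Its image is a curve, which proves the claim.

Now let $\beta\in W\cap\widehat L$. Its support is countable, so it vanishes on infinitely many divisors vertical for $F$. Represent $\beta$ modulo $\ell^n$ by $h\in L^\times$. Shrink $Y$ so that $h$ is a unit and $Y\to C$ is a smooth morphism whose nonempty fibres are geometrically integral.

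The cover $t^{\ell^n}=h$ splits completely over infinitely many closed fibres. By constructibility of the number of geometric components, it splits over the geometric generic fibre. Thus $h$ is an $\ell^n$-th power in $L\overline F$, and Kummer theory gives $h\in F^\times L^{\times\ell^n}$. This holds for every $n$, so $\beta\in\widehat F$. ∎

## 4. Recovering the rational structure

Call a class of $H_F$ *ramified* if it has a nonzero residue at some point of the projective curve $C$.

**Lemma 3.** *Let $F_1,F_2,F_3$ be distinct curve subfields of $L$, and let $0\neq\alpha_i\in H_{F_i}$ satisfy $\alpha_1+\alpha_2+\alpha_3=0$. If $\alpha_1$ is ramified, there is $\epsilon\in\Lambda^\times$ with $\alpha_i\in\epsilon\,\mathbb Q\cdot[F_i^\times]$ for all $i$.*

*Proof.* Over all but finitely many points of $C_1$ there is a prime divisor of $Y$ that is vertical for neither $F_2$ nor $F_3$. The residues of $\alpha_2$ and $\alpha_3$ vanish there. So $\alpha_1$ is a finite class of $F_1$, and likewise for $\alpha_2$ and $\alpha_3$. Write $\alpha_i=g_i^*\xi_i$, with $g_i\in G_i(F_i)$ generating and $\xi_i$ faithful.

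After translation, $(g_1,g_2,g_3)$ generates a subvariety $S\subseteq G_1\times G_2\times G_3$. By Lemma 1(a), $\xi_1+\xi_2+\xi_3$ vanishes on $S$. Since $\xi_3$ is faithful, $S\cap G_3$ is finite.

The fields $F_1,F_2$ are algebraically independent, so $(g_1,g_2)$ generates $G_1\times G_2$. Hence $S\to G_1\times G_2$ is an isogeny, and
$$Ng_3=u_1g_1+u_2g_2$$
for some $N\ge1$ and homomorphisms $u_i:G_i\to G_3$. Pulling back $\xi_3$, and using (2) and Lemma 1(a), gives $u_i^*\xi_3=-N\xi_i$. In particular $u_1$ and $u_2$ have finite kernels.

The closures $B_1,B_2,B_3$ of the images of $u_1g_1,u_2g_2,Ng_3$ are therefore irreducible curves. Independence of $F_1,F_2$ gives $B_1+B_2\subseteq B_3$. So $b+B_2=B_3$ for every $b\in B_1$, and the stabilizer of $B_3$ contains $B_1-B_1$. Thus $B_3$ is a coset of a one-dimensional subgroup. Since $Ng_3$ generates $G_3$, we get $\dim G_3=1$, and the $u_i$ are isogenies.

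If $G_1$ were an elliptic curve, $g_1$ would extend to $C_1$ and $\alpha_1$ would be unramified. So $G_3=\mathbb G_m$, and $\xi_3$ is $\epsilon$ times the class of the coordinate. Then $\alpha_3=\epsilon[g_3]$ and $\alpha_i=-(\epsilon/N)[u_ig_i]$ for $i=1,2$. ∎

For $x\in K\setminus k$, let $W_x$ be the span of $\phi[k(x)^\times]$.

**Proposition 4.** *Let $\phi$ be injective. Suppose that each $W_x$ lies in $H_{F_x}$ for a curve subfield $F_x\subseteq L$, and that the $F_x$ are not all equal. Then there is $\epsilon\in\Lambda^\times$ with $\phi[x]\in\epsilon\,\mathbb Q\cdot[F_x^\times]$ for all $x\in K\setminus k$.*

*Proof.* By (2), $F_y=F_x$ for every nonconstant $y\in k(x)$. Also by (2), if $F_x\ne F_y$, then $xy$ is nonconstant and $F_{xy}$ differs from both.

Since $W_x$ is infinite-dimensional, some $\phi[x_0]$ is ramified. For any $y$ with $F_y\neq F_{x_0}$, apply Lemma 3 to $\phi[x_0]+\phi[y]-\phi[x_0y]=0$. This proves the assertion for $x_0$ and $y$. A nonzero residue of $\phi[x_0]$ determines $\epsilon$ modulo $\mathbb Q^\times$, so one $\epsilon$ works for all these $y$.

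Each such $\phi[y]$ is ramified too. Using $y$ in place of $x_0$ treats the elements $z$ with $F_z=F_{x_0}$. ∎

## 5. Recovering addition

Let $\Omega=\overline L$. The group $\Omega^\times/k'^\times$ is a $\mathbb Q$-vector space containing $(L^\times/k'^\times)\otimes\mathbb Q$. We write it additively, with classes $[A]$. A nonzero rational number is *prime to $p$* if its numerator and denominator are.

**Proposition 5.** *Let $\psi:K^\times/k^\times\to\Omega^\times/k'^\times$ be an injective homomorphism. For nonconstant $x$, let $\Omega_x$ be the algebraic closure of $k'(X)$, where $[X]=\psi(x)$. Assume that $\Omega_y=\Omega_x$ for all nonconstant $y\in k(x)$, and that the $\Omega_x$ are not all equal.*

*Then there is a unique pair $(\rho,\sigma)$, with $\rho\in\mathbb Q^\times$ prime to $p$ and $\sigma:K\to\Omega$ a field embedding, such that $[\sigma x]=\rho\psi(x)$ for all $x\in K^\times$.*

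*Proof.* Call nonconstant $x,y$ *independent* if $\Omega_x\ne\Omega_y$. Then $xu$ and $y$ are independent for every $u\in k(y)^\times$. Two nonconstant elements that are not independent are both independent of a third.

**Step 1: a degeneration.** Let $x,y$ be independent and let $[X]=\psi(x)$. On $\Omega'=\overline{\Omega_y(X)}$ choose a $\mathbb Q$-valued valuation $\nu$ that is trivial on $\Omega_y$ and has $\nu(X)\ne0$. Either sign of $\nu(X)$ is possible. The residue field is $\Omega_y$.

Write $A\sim B$ if $A/B$ is a unit with residue in $k'$, and use the same symbol for classes. Then
$$\Omega'^\times/\!\sim\ =\ \mathbb Q[X]\oplus\Omega_y^\times/k'^\times,$$
where $\mathbb Q[X]$ is the line spanned by $[X]$. If $\nu(T)\ne0$, then $\nu$ has residue field $k'$ on $\overline{k'(T)}$. So every nonzero element of that field is $\sim T^r$ for a unique $r\in\mathbb Q$.

For $t\in x^{\pm1}k(y)^\times$ we can therefore define $r(t)$ by $\psi(1-t)\sim r(t)\psi(t)$. It satisfies $r(1/t)=1-r(t)$.

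Put $z=y-x$. For $a\in k$ put $t_a=x/(y-a)$ and $r_a=r(t_a)$. Since $z-a=(y-a)(1-t_a)$,
$$\psi(z-a)\sim(1-r_a)\psi(y-a)+r_a\psi(x).$$
If some $r_a\ne0$, then $\nu$ is nontrivial on $\Omega_z$, so all the right-hand sides are proportional. The class $\psi(x)$ and the classes $\psi(y-a)$ are linearly independent, so this forces $r_a=1$ for all $a$. Thus $r_a$ is independent of $a$ and equals $0$ or $1$.

The same argument applies with $1/x$ in place of $x$, and with any nonconstant $u\in k(y)$ in place of $y$. So the function
$$u\longmapsto r(x/u)=1-r(x^{-1}/u^{-1})$$
is invariant under translations of $u$ and under translations of $u^{-1}$. These generate $\mathrm{PGL}_2(k)$. Hence $r(x/y)=r(xy)=1-r(x^{-1}/y)$. Replacing $x$ by $1/x$ if necessary, we can always arrange that $r(x/y)=0$.

**Step 2: the first-order term.** Suppose $r(x/y)=0$. For $a=0,1$, choose $Y_a$ with $[Y_a]=\psi(y-a)$. Since $r_a=0$, the class $\psi(1-t_a)$ has a representative $1+e_a$ with $0\ne e_a\in\Omega_{t_a}$ and $\nu(e_a)>0$. So
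$$e_a\sim(X/Y_a)^{\rho_a},\qquad\rho_a\in\mathbb Q^\times.$$

The two elements $Y_a(1+e_a)$ lie in $\Omega_z$, so they satisfy an irreducible polynomial equation $f=0$ over $k'$. Reduction gives $f(Y_0,Y_1)=0$.

Assume that $dY_0$ and $dY_1$ are nonzero differentials of the field $k'(Y_0,Y_1)$. The partial derivatives $f_0,f_1$ at $(Y_0,Y_1)$ are not both zero, and $f_0\,dY_0+f_1\,dY_1=0$. So both are nonzero. Taylor's formula gives
$$\nu(Y_0f_0e_0+Y_1f_1e_1)\ge2\min(\nu e_0,\nu e_1).$$
Hence $\nu e_0=\nu e_1$, so $\rho_0=\rho_1$, and $(Y_1/Y_0)^{\rho_0}\sim e_0/e_1\sim Y_1f_1/(Y_0f_0)$. The outer terms lie in $\Omega_y$, so
$$\Big[\frac{d\log Y_0}{d\log Y_1}\Big]=\rho_0\,\psi\Big(\frac{y-1}{y}\Big).\tag{3}$$

**Step 3: canonical representatives.** Let $y$ be any nonconstant element. At most one of the forms $d\log Y_0$, $d\log Y_1$, $d\log(Y_1/Y_0)$ of $k'(Y_0,Y_1)$ vanishes. The six substitutions generated by $y\mapsto1-y$ and $y\mapsto1/y$ preserve this field and realize all permutations of the three forms, up to sign.

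So (3) applies to at least one transform of $y$. It shows that the ratio of two of the forms is nonconstant, so the third is nonzero as well. Therefore (3) applies to all six transforms. Define
$$\tilde y=\frac{d\log Y_1}{d\log(Y_1/Y_0)}\in\Omega_y.$$
The definition gives $\widetilde{1-y}=1-\tilde y$.

Apply (3) to $1/(1-y)$, to $1/y$ and to $y$. It shows that $[\tilde y]$, $[1-\tilde y]$ and $[(1-\tilde y)/\tilde y]$ are nonzero multiples of $\psi(y)$, $\psi(1-y)$ and $\psi((1-y)/y)$ respectively. By linear independence the three multipliers agree. Thus
$$[\tilde y]=\rho(y)\psi(y),\qquad[1-\tilde y]=\rho(y)\psi(1-y),\tag{4}$$
where $\rho(y)$ is the number $\rho_0$ in (3).

We also have the following characterization.

$(*)$ *If $[s]=\lambda\psi(y)$ and $[1-s]=\lambda\psi(1-y)$ with $\lambda$ prime to $p$, then $s=\tilde y$.*

Indeed, up to constants $Y_0=s^{1/\lambda}$ and $Y_1=(1-s)^{1/\lambda}$. These are separable over $k'(s)$, and computing $\tilde y$ with the derivation $d/ds$ gives $s$.

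Write $\rho(y)=q\lambda$ with $q\in p^{\mathbb Z}$ and $\lambda$ prime to $p$. Applying $(*)$ to $s=\tilde y^{1/q}$ gives $q=1$. So $\rho(y)$ is prime to $p$. Statement $(*)$ also proves the uniqueness in the proposition.

**Step 4: $\rho(y)$ is constant.** Let $t,y$ be independent and put $x=ty$. Choose $\nu$ as in Step 1 with $\nu(\tilde t)>0$. By (4), $\psi(1-t)$ is represented by $(1-\tilde t)^{1/\rho(t)}$. So $r(x/y)=0$. Since $\rho(t)$ is prime to $p$, we get $e_0\sim\tilde t\sim(X/Y_0)^{\rho(t)}$. Now (3) gives $\rho(y)=\rho(t)$. Hence $\rho(y)$ is a constant $\rho$.

**Step 5: the embedding.** Let $x,y$ be independent. By (4), $\widetilde{x/y}=c\,\tilde x/\tilde y$ with $c\in k'^\times$, and so $\rho\psi(y-x)=[\tilde y-c\tilde x]$. The same reasoning for $1-x$ and $1-y$ gives
$$\rho\psi(y-x)=[1-\tilde y-c'(1-\tilde x)]$$
with $c'\in k'^\times$. The elements $1,\tilde x,\tilde y$ are linearly independent over $k'$, so $c'=1$ and then $c=1$. Replacing $x$ by $xy$, we get $\widetilde{xy}=\tilde x\tilde y$ for independent $x,y$.

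Set $\sigma(0)=0$, and $\sigma(u)=\tilde u$ for nonconstant $u$. For $a\in k^\times$ set $\sigma(a)=\widetilde{ay}/\tilde y\in k'^\times$. This does not depend on the nonconstant element $y$, because $\widetilde{ay}\,\tilde x=\widetilde{axy}=\widetilde{ax}\,\tilde y$ for independent $x,y$.

Put $\Omega_u=k'$ for constant $u$. Then $\sigma(uy)=\sigma(u)\sigma(y)$ whenever $\psi(y)\notin[\Omega_u^\times]$. Given $u,u'\in K^\times$, choose $y$ so that this condition holds for the pairs $(u',y)$, $(u,u'y)$ and $(uu',y)$. This is possible with $y=x_1^mx_2^n$ for independent $x_1,x_2$, since each condition excludes at most one line in $\mathbb Z^2$. Then $\sigma(uu')\sigma(y)=\sigma(u)\sigma(u')\sigma(y)$, so $\sigma$ is multiplicative.

The identity $\widetilde{1-y}=1-\tilde y$ now gives $\sigma(u-v)=\sigma(u)-\sigma(v)$ for $k$-linearly independent $u,v$. In particular $\sigma(-1)=-1$. For distinct proportional $u,v\ne0$, choose $w\notin ku$ and apply this to $u-v=(u-w)-(v-w)$. So $\sigma$ is a field embedding, and (4) gives $[\sigma x]=\rho\psi(x)$. ∎

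**Corollary 6.** *Let $\phi$ be admissible, in either theory, and suppose each $W_x$ lies in $H_{F_x}$ for a curve subfield $F_x$. Then $\phi$ is geometric, and $(\epsilon,\sigma)$ is unique up to Frobenius.*

*Proof.* If all $F_x$ were equal to $F$, every product $\phi[x]\cup\phi[y]$ would vanish. For generic cohomology this uses that a class of $H_F$ which is finite on $L$ is finite on $F$. So Proposition 4 applies. It gives $\phi[x]=\epsilon\psi(x)$, where $\psi$ takes values in $(L^\times/k'^\times)\otimes\mathbb Q$ and satisfies the hypotheses of Proposition 5.

Let $(\rho,\sigma)$ be the resulting pair. The group $\operatorname{Aut}(\Omega|L)$ fixes $\psi$, so by uniqueness it fixes $\sigma$. Hence $\sigma(K)\subseteq L^i$, and $\sigma$ extends to $K^i$. Injectivity of $\psi$ gives $\sigma^{-1}(k')=k$.

Suppose also $\phi[x]=\epsilon'[\sigma'x]$. Taking a residue shows that $\epsilon/\epsilon'$ is rational. After a Frobenius twist it is prime to $p$, and the uniqueness in Proposition 5 applies. ∎

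## 6. Continuous isomorphisms send Kummer classes to finite classes

In this section $d\ge2$ and $\phi:H_K\to H_L$ is a continuous cup-isomorphism. By the open mapping theorem there is $B\ge1$ with $\|\phi^{\pm1}\|\le B$.

### Local theory

For a field $M$ of any characteristic, put $H_M=\widehat M\otimes\mathbb Q$. Its continuous dual is $\mathcal G_M=\operatorname{Hom}(M^\times,\mathbb Z_\ell)\otimes\mathbb Q$. Two elements $f,g\in\mathcal G_M$ *alternate* if $f(x)g(1-x)=f(1-x)g(x)$ for all $x\ne0,1$.

For a valuation $v$, let $\mathcal I_v\subseteq\mathcal D_v\subseteq\mathcal G_M$ be the annihilators of the units $U_v$ and of the principal units $U_v^1$. An element is *valuative* if it lies in some $\mathcal I_v$. We use the following results of [BT1] and [T3], in the form given in [T1, Facts 2.1, 2.2, 3.2, Lemma 2.5 and Theorem 2.6].

* **(V1)** If $\operatorname{char}M\ne\ell$, then $f,g$ alternate if and only if $f(\alpha)g(\beta)=f(\beta)g(\alpha)$ whenever $\alpha\cup\beta=0$.
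* **(V2)** The elements $f,g$ alternate if and only if, for some $v$, they lie in $\mathcal D_v$ and $\mathcal I_v\cap\langle f,g\rangle$ has codimension at most one in $\langle f,g\rangle$.
* **(V3)** A set $\Sigma$ of pairwise alternating valuative elements lies in $\mathcal I_v$ for a valuation $v=v_\Sigma$ that coarsens every other such valuation. The elements alternating with all of $\Sigma$ are exactly those of $\mathcal D_{v_\Sigma}$.
* **(V4)** The transcendence degree of a function field is the largest dimension of a subspace of pairwise alternating elements.

Thus $\Phi=\phi^*:\mathcal G_L\to\mathcal G_K$ preserves alternation in both directions, and $\operatorname{trdeg}(L|k')=d$.

Abhyankar's inequality says that $\operatorname{rank}(vK/vk)+\operatorname{trdeg}(Kv|kv)\le d$. If equality holds, we call $v$ *Abhyankar*. In that case $vK/vk$ is free of finite rank and $Kv|kv$ is finitely generated. So there is a splitting
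$$K^\times/k^\times\cong(vK/vk)\oplus(Kv^\times/kv^\times)\oplus(U_v^1k^\times/k^\times).$$
It follows that, isometrically,
$$\mathcal D_v/\mathcal I_v=\mathcal G_{Kv},\qquad \mathcal I_v^\perp/\mathcal D_v^\perp=H_{Kv}.\tag{5}$$
If moreover $Kv\neq kv$, then $\mathcal D_v$ contains a pair that does not alternate. To get one, take a nonconstant $t\in Kv$ and lift the orders along a zero of $t$ and along a zero of $1-t$.

The next lemma uses an approximation in the spirit of Pop's density theorem [P3].

**Lemma 7.** *If $u$ is a valuation of $K$ with $uK/uk\cong\mathbb Z^d$, then $\Phi^{-1}(\mathcal I_u)$ consists of valuative elements. The same holds with $K$ and $L$ exchanged.*

*Proof.* Suppose a non-valuative $f$ alternates with $g_1$ and $g_2$. We first show that $g_1,g_2$ alternate. By (V2) there are $v_i,c_i$ with $f\in\mathcal D_{v_i}$ and $g_i-c_if\in\mathcal I_{v_i}$. If $v_1,v_2$ were incomparable, the approximation theorem would give $U^1_{v_1}U^1_{v_2}=U_w$ for their finest common coarsening $w$, and $f$ would be valuative. So they are comparable. Then the $g_i-c_if$ lie in one $\mathcal I_v$, and $g_1,g_2$ alternate by bilinearity.

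Consequently $\Phi^{-1}(\mathcal I_v)$ consists of valuative elements whenever $v$ is Abhyankar and $Kv\ne kv$.

Next, a pointwise limit of valuative elements $f_i\in\mathcal I_{w_i}$ is valuative. Indeed, valuation rings form a compact subset of $\{0,1\}^L$, and the limit kills the units of any cluster point of the $w_i$.

It therefore suffices to write each $f\in\mathcal I_u$ as a pointwise limit on $K^\times$ of a bounded net $f_i\in\mathcal I_{v_i}$, with $v_i$ Abhyankar of residual transcendence degree $d-1$. Boundedness makes the convergence hold on all of $H_K$.

Choose $t_1,\dots,t_d$ whose values form a basis of $uK/uk$, and scale $f$ so that all $f(t_j)\in\mathbb Z_\ell$. On $k(t_1,\dots,t_d)$ consider the valuations
$$v_\gamma\Big(\sum c_at^a\Big)=\min_a\big(u(c_a)+a\cdot\gamma\big).$$
The restriction of $u$ has this form, and for it the minimum is always attained only once. For finitely many polynomials, requiring the same unique minimal terms imposes finitely many strict linear inequalities on $\gamma$.

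These inequalities have a solution $\gamma=\gamma^0+\mathbf m\delta$, where $\gamma^0\in(uk)^d$, $\delta$ is a positive infinitesimal, and $\mathbf m\in\mathbb Z^d\setminus\{0\}$ satisfies $m_j\equiv f(t_j)\pmod{\ell^n}$ for any prescribed $n$. If $uk\ne0$, they are solvable in this divisible ordered group, and any $\mathbf m$ works. If $uk=0$, they define a nonempty open cone in $\mathbb Q^d$, which meets every congruence class.

Such a $v_\gamma$ is Abhyankar of residual transcendence degree $d-1$. The coefficient of $\delta$ is an element of $\mathcal I_{v_\gamma}$ taking the value $m_j$ at $t_j$. Letting the set of polynomials and $n$ grow gives a net $v_i$ converging to the restriction of $u$.

Extend the $v_i$ to the normal closure of $K$ over $k(t_1,\dots,t_d)$, and pass to a convergent subnet. After conjugating the whole net by one automorphism, its limit restricts to $u$ on $K$. The characters extend to $f_i\in\mathcal I_{v_i}$ on $K$, with denominators dividing $[K:k(t_1,\dots,t_d)]!$. So they are bounded.

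Every element of $K^\times$ is a constant times a monomial in the $t_j$ times a $u$-unit. That unit is eventually a $v_i$-unit. Hence $f_i\to f$. ∎

### Test curves

Fix a normal projective model $Y\subseteq\mathbb P^N$ of $L$, and let $g_0$ be the genus of a general linear curve section. For $\alpha\in H_L$ and $\eta>0$ put
$$s_\eta(\alpha)=\sum_{|\partial_A\alpha|\ge\eta}\deg A,$$
a finite sum over prime divisors $A\subset Y$. The class $\alpha$ is finite exactly when $s_\eta(\alpha)$ stays bounded as $\eta\to0$.

**Lemma 8.** *Given finitely many pairs $(\alpha,\eta)$, there is an Abhyankar valuation $w$ of $L$ with the following properties.*

1. *The field $k'w$ is algebraic over a finite field of characteristic $\ne\ell$, and $Lw$ is the function field of a smooth projective curve $C$ of genus $g_0$.*
2. *$w=v_{\mathcal I_w}$.*
3. *The characters $\operatorname{ord}_P$, for $P\in C$, have lifts $f_P\in\mathcal D_w$ such that $\#\{P:|f_P(\alpha)|\ge\eta\}=s_\eta(\alpha)$ for each given pair.*

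*Proof.* For each pair choose $h\in L^\times$ and $j$ with $\|\alpha-\ell^{-j}[h]\|<\eta$. Spread out $Y$, these functions and the components of their divisors over a finitely generated subring $R\subset k'$ containing $1/\ell$. After localizing $R$, we may assume the following:

* the family is flat, with normal integral geometric fibres;
* the components specialize to distinct prime divisors of the same degrees;
* each $h$ specializes to a nonzero function with the specialized divisor.

Choose a valuation ring $\mathcal O\supseteq R$ of $k'$ whose residue field is algebraic over a finite field. Let $\overline Y$ be the special fibre over $\mathcal O$. The model over $\mathcal O$ is smooth at the generic point of $\overline Y$. So its local ring there is a valuation ring of $L$ with the same value group as $\mathcal O$.

By Bertini, a general linear curve section $C$ of $\overline Y$ is smooth and irreducible, lies in the smooth locus, and meets the union of the specialized components transversally. Its genus is $g_0$, because the Hilbert polynomial is constant in the family.

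Compose the valuation above with the rank $d-1$ flag valuation given by the hyperplanes that cut out $C$. The result $w$ satisfies (1). The smallest nonzero convex subgroup of its value group is a copy of $\mathbb Z$ not killed by $\mathcal I_w$, which gives (2).

Choose lifts $f_P$ of norm one. Each $h$ is a $w$-unit. Each component $A$ of its divisor contributes exactly $\deg A$ points $P$, and at these points $f_P[h]=\partial_A[h]$. The ultrametric inequality now gives (3). ∎

**Proposition 9.** *The class $\phi[x]$ is finite for every $x\in K^\times$.*

*Proof.* **Matching curves.** Let $w$ be as in Lemma 8. Lemma 7, applied to the refinement of $w$ by a point of $C$, shows that $\Phi(\mathcal I_w)$ consists of valuative elements. Put $v=v_{\Phi(\mathcal I_w)}$. By (V3), $\mathcal D_v=\Phi(\mathcal D_w)$.

This space contains a non-alternating pair, so $\mathcal D_v\ne\mathcal I_v$ and $Kv\ne kv$. Also $\dim\mathcal I_v\ge d-1$. By Abhyankar's inequality, $v$ is Abhyankar, $\mathcal I_v=\Phi(\mathcal I_w)$, and $Kv$ is the function field of a smooth projective curve $C'$ over $kv$. By (5), $\phi$ induces an isomorphism $\bar\phi:H_{Kv}\to H_{Lw}$ with $\|\bar\phi^{\pm1}\|\le B$.

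Let $Q\in C'$, and let $u$ be the corresponding refinement of $v$. By Lemma 7 and (V3), $\Phi^{-1}(\mathcal I_u)\subseteq\mathcal I_{w'}$ for some valuation $w'$. By Lemma 8(2), $w'$ properly refines $w$. Since $k'w$ is algebraic over a finite field, every nontrivial valuation of $Lw$ comes from a point of $C$. So there is $P=P(Q)\in C$ with
$$\operatorname{ord}_P\circ\bar\phi=c_Q\operatorname{ord}_Q,\qquad |c_Q|\ge B^{-1}.\tag{6}$$

The map $Q\mapsto P(Q)$ is injective by (6). Suppose it missed a point $P_0$. The Jacobian of $C$ is torsion, so some function $h$ has divisor $n(P_0-P(Q))$ with $n>0$. Then $\bar\phi^{-1}[h]$ would have exactly one nonzero residue on $C'$, whereas residues sum to zero. So the map is bijective.

**Choice of $w$.** Fix a nonconstant $x$. The classes with empty support on $Y$ form a finite-dimensional space. Hence, for distinct $a,b$ outside a finite subset of $k$, both $\phi[x-a]$ and $\phi[(x-a)/(x-b)]$ have nonempty support.

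After translating $x$, we may choose five distinct constants $a_1=0,\ a_2=1,\ a_3,a_4,a_5$ outside this finite set, with $a_3=\ell$ if $\operatorname{char}k=0$. We prove that $\alpha_a=\phi[x-a]$ is finite for every $a\in k$, so the translation is harmless. Put $s_i=s_{1/B}(\alpha_{a_i})$.

Fix $a$ and $\eta$. Apply Lemma 8 to the following data:

* the pair $(\alpha_a,\eta)$;
* the pairs $(\alpha_{a_i},1/B)$;
* the classes $\alpha_{a_i}$ and $\alpha_{a_i}-\alpha_{a_j}$ for $i\ne j$, with thresholds so small that the corresponding sums are positive.

By the last item, $\mathcal D_w$ kills none of these classes. So none of the elements $x-a_i$ and $(x-a_i)/(x-a_j)$ lies in $k^\times U_v^1$. The ultrametric inequality forces $v(x-a_i)=v(a_i-a_j)$ for all $i\ne j$. All these values therefore equal $v(a_2-a_1)=0$.

Consequently the residues $\bar a_i$ are distinct, $\bar x$ is nonconstant, and $\operatorname{char}kv\ne\ell$. By (6), $\bar\phi$ identifies the spaces of unramified classes of the two curves. So $C'$ has genus $g_0$.

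**The Hurwitz bound.** Write $\bar x=x_1^q$, where $x_1:C'\to\mathbb P^1$ is separable of degree $n$ and $q$ is a power of the characteristic exponent of $kv$.

Let $Q$ be a zero of $\bar x-\bar a_i$ at which $x_1$ is unramified. Its order $q$ is an $\ell$-adic unit, so $|f_{P(Q)}(\alpha_{a_i})|\ge1/B$ by (6). There are at most $s_i$ such points. The remaining points of that fibre contribute at least $(n-s_i)/2$ to the different. Hurwitz's formula gives
$$2g_0-2\ge-2n+\sum_{i=1}^5\frac{n-s_i}2,\qquad\text{so}\qquad n\le4g_0+\sum_is_i.$$

If $v(a)<0$, then $x-a\in k^\times U_v^1$. Otherwise $x-a$ reduces to $\bar x-\bar a$, which has at most $2n$ distinct zeros and poles. In both cases (6) and Lemma 8(3) give
$$s_\eta(\alpha_a)\le2n\le8g_0+2\sum_is_i.$$
This bound does not depend on $\eta$, so $\alpha_a$ is finite. ∎

## 7. Proofs of the main results

**Theorems A, B and C.** In each case $\phi$ is admissible. So each $W_x$ is infinite-dimensional, and the cup product vanishes on it.

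* In Theorem A, $W_x$ consists of finite classes by definition.
* In Theorem B, it consists of finite classes by Proposition 9.
* In Theorem C, it has no countable dense subset, because the uncountably many classes $[x-a]$ are at mutual distance one.

Proposition 2 and Corollary 6 now show that $\phi$ is geometric, with the stated uniqueness. In Theorems B and C, Kummer classes span a dense subspace, so $\phi=\epsilon\sigma_*$.

If $\phi$ is a cup-isomorphism, the same argument applies to $\phi^{-1}$ and gives an embedding $\sigma':L^i\to K^i$. By uniqueness, $\sigma'\sigma$ and $\sigma\sigma'$ are powers of Frobenius. So $\sigma$ is an isomorphism. ∎

**Corollary D.** Trivialize $\mathbb Z_\ell(1)$ over $k$ and over $k'$. Then $H_K=\operatorname{Hom}_{\rm cont}(\mathrm{Gal}_K,\mathbb Q_\ell)$ with the supremum norm. The map $\phi=\Theta^*$ respects cup products. It is bounded above and below, because the image of $\Theta$ has finite index.

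By the Merkurjev–Suslin theorem, the products $[x]\cup[y]$ span an $\ell$-adically dense submodule of $H^2(K,\mathbb Z_\ell)$. The group $H^2(L,\mathbb Z_\ell)\cong T_\ell\mathrm{Br}(L)$ is torsion-free and separated. So the hypothesis on $H^2$ makes $\phi$ admissible, and Theorem C gives a pair $(\epsilon,\sigma_K)$.

Let $K'|K$ be finite Galois, and define $L'|L$ by $\mathrm{Gal}_{L'}=\Theta^{-1}(\mathrm{Gal}_{K'})$. Restriction from $L$ to $L'$ is injective on rational cohomology, so Theorem C also applies to $H_{K'}\to H_{L'}$. By uniqueness we can normalize its scalar to be $\epsilon$. This determines an embedding $\sigma_{K'}$, and these embeddings are compatible as $K'$ varies. Their union is an embedding $\sigma:\overline K\to\overline L$.

For $\tau\in\mathrm{Gal}_L$, the map $H_{K'}\to H_{L'}$ intertwines the actions of $\Theta(\tau)$ and $\tau$. So $\tau^{-1}\sigma_{K'}\Theta(\tau)$ induces the same map as $\sigma_{K'}$. Uniqueness gives $\tau\sigma=\sigma\Theta(\tau)$. ∎
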